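\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\slim}{s-lim}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

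\begin{document}

\title{On the stability of quantum systems under two-frequency driving
  of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
  We study Hamiltonians of the form
  $H_0+V(\theta_1+\omega_1t,\theta_2+\omega_2t)$, where $H_0$ is an
  arbitrary self-adjoint operator and $V$ is a smooth trace class
  valued function on the torus, of any size. We first prove that the
  wave operators for the corresponding pair of quasi-energy operators
  exist and are complete for almost every frequency vector. This
  extends the Kato--Rosenblum theorem, and Howland's periodic version
  of it, to two frequencies. A two-level example shows that
  exceptional frequencies do occur. When $H_0$ has a pure point
  spectrum, possibly dense, we then obtain rapidly decreasing bounds
  on transition amplitudes which are uniform in time. As an
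  application, Anderson localization on $\Z^d$ is shown to survive any
  smooth, spatially decaying two-frequency drive, almost surely and
  for almost every frequency vector. For two frequencies this removes
  the smallness assumption from the stability theorem of Bourgain and
  Wang, and adds dynamical localization to it.
\end{abstract}

\section{Introduction}

This paper concerns quantum systems whose Hamiltonian
$H_0+V(\theta+\omega t)$ depends on time quasi-periodically, with a
frequency vector $\omega\in\R^2$. The long time behavior of such a
system is governed by the quasi-energy operator
$K=-\ii\,\omega\cdot\partial_\theta+H_0+V(\theta)$, see
\cite{Bellissard,JL}. The stability problem asks which spectral and
dynamical properties of $H_0$ survive the driving.

For a single frequency there is a general answer which requires no
smallness. The Kato--Rosenblum theorem \cite{Kato57,Rosenblum} says
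that the absolutely continuous part of a self-adjoint operator is
invariant under trace class perturbations, and Howland
\cite{Howland79} proved the same for time-periodic trace class
perturbations. The reason is that the two monodromy operators differ
by a trace class operator. With two frequencies the monodromy operator
acts on functions of the remaining angle, and the difference is in
general not even compact. The conclusion may fail too: already a
two-level system can have absolutely continuous quasi-energy spectrum
\cite{BJL}. Accordingly, the stability results for infinitely many
bound states rest on the KAM method or on multiscale analysis, and
they need a small parameter \cite{BG01,EK,BW}. For two levels there is
also a global theory, which yields the density of reducible systems
\cite{Krikorian}.

The problem is particularly delicate when $H_0$ has a dense point
spectrum, as in the Anderson model. Soffer and Wang \cite{SW} proved
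that localization at large disorder persists under spatially localized
periodic perturbations, and Ducatez and Huveneers \cite{DH} treated
weak periodic perturbations without spatial decay. The quasi-periodic
case is the subject of a theorem of Bourgain and Wang \cite{BW}. They
consider drives $\sum_kW_k(y)\cos(\theta_k+\omega_kt)$ which decay in
$y\in\Z^d$. For large disorder and small $W_k$ they show that $K$ has
a pure point spectrum, with large probability and for a set of
frequencies of large measure. To our knowledge it has remained open
whether localization survives a quasi-periodic drive which is not
small. Results valid at all couplings have appeared lately for other
driven models, notably the kicked rotor \cite{ShiWen}.

Here we settle the case of two frequencies. Theorem~\ref{thm:KR} shows
that the Kato--Rosenblum theorem holds for every $H_0$, every
sufficiently smooth trace class valued $V$ and almost every $\omega$.
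Theorem~\ref{thm:stab} gives bounds on transition amplitudes, uniform
in time, for an operator $H_0$ with pure point spectrum and without
any gap condition. Theorem~\ref{thm:Anderson} applies them to the
Anderson model. Whenever this model is localized at all energies, for
instance at any disorder if $d=1$, it remains localized under a
smooth, rapidly decaying two-frequency drive of arbitrary amplitude.
This holds with probability one and for almost every $\omega$, and all
moments of the position stay bounded for every initial phase $\theta$.
In contrast to \cite{BW} we do not treat three or more frequencies,
where strong driving is expected to behave differently \cite{LCC}, and
the decay we obtain is faster than any power rather than exponential.

In the Fourier representation $K$ acts on the lattice $\Z^2$. A new
absolutely continuous state has to escape to infinity in this lattice.
We show that translation covariance then forces some state to cross a
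given cut of the lattice with probability one. This is a
time-dependent counterpart of Kotani's theorem \cite{Kotani},
formulated with the asymptotic projections of Davies and Simon
\cite{DS}, see also \cite{BRS}. Such a state makes a certain
determinant vanish. The determinant is built from the retarded
resolvent on one side of the cut and the advanced resolvent on the
other, and for this reason it is a boundary value of an analytic
function of $\omega_2/\omega_1$. Hence it can vanish only on a null
set. The use of complex frequencies in small divisor problems goes
back to Kolmogorov and Arnold \cite{Arnold}. To pass from singular
spectrum to localization we combine a multiscale argument with two
known devices, the elimination of double resonances by varying the
frequency \cite{BoGo,BW} and spectral averaging
\cite{SimonWolff,Howland87,CH}.

\section{The quasi-energy operator}
\label{sec:K}

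Let $H_0$ be a self-adjoint operator in a separable Hilbert space
$\sH$. Let $\T=\R/2\pi\Z$, with the normalized measure, and let
$V(\theta)=\sum_{m\in\Z^2}V_me^{\ii m\cdot\theta}$ be a Hermitian
operator-valued function on $\T^2$. We write $\|\cdot\|_1$ and
$\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm, $|S|$
for the Lebesgue measure and $c$ for various constants. Throughout the
paper we assume that
\begin{equation}
  \label{eq:smooth}
  \|V_m\|_1\leq c\,(1+|m|)^{-7}.
\end{equation}
This holds if $V$ is of class $C^7$ in the trace norm. In the space
$\sK=L^2(\T^2,\sH)$ we set
\[
K_0=-\ii\,\omega\cdot\partial_\theta+H_0,\qquad K=K_0+V,\qquad
G(z)=(K-z)^{-1}.
\]
If $U_\theta(t)$ is the propagator of $H_0+V(\theta+\omega t)$ from
time $0$ to time $t$ then
\begin{equation}
  \label{eq:prop}
  (e^{-\ii tK}f)(\theta+\omega t)=U_\theta(t)f(\theta).
\end{equation}

We fix $\omega_1\neq0$ and vary $\omega_2$. Dividing $K$ by
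$\omega_1$, we may assume in all proofs that $\omega=(1,\alpha)$. The
Fourier series identifies $\sK$ with $\ell^2(\Z^2,\sH)$, and then
\[
K_0=N_1+\alpha N+H_0,
\]
where $N_1$ and $N$ multiply by the coordinates $n_1$ and $n_2$. The
subspace on which $N=k$ is called the $k$th \emph{layer}, and $\chi_k$
is the projection onto the layers with $N>k$. The shifts
$(T_mf)(n)=f(n+m)$ satisfy
\begin{equation}
  \label{eq:cov}
  T_m^\ast KT_m=K-m_1-\alpha m_2,\qquad T_m^\ast NT_m=N-m_2 .
\end{equation}

We need a factorization of $V$. Choose a Hermitian Hilbert--Schmidt
operator $B$ in $\sH$, bounded operators $v_m=v_{-m}^\ast$, and a
positive even sequence $w\in\ell^2(\Z)$, non-increasing in $|k|$, such
that
\begin{equation}
  \label{eq:fact}
  V_m=Bv_mB,\qquad \sum_{m_1\in\Z}\|v_{(m_1,k)}\|\leq w(k)^4 .
\end{equation}
This is possible. Indeed, the operator
$B^2=\sum_{V_m\neq0}\|V_m\|_1^{-1/2}|V_m|$ is trace class by
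(\ref{eq:smooth}). Since $V_m^\ast=V_{-m}$, the polar decomposition
gives $|\langle f,V_mg\rangle|\leq\|V_m\|_1^{1/2}\|Bf\|\|Bg\|$. So one
can take $\|v_m\|\leq\|V_m\|_1^{1/2}$ and $w(k)=c(1+|k|)^{-5/8}$. We
write $V=BvB$. For a real sequence $a\in\ell^2(\Z)$ set
\[
C[a]=a(N)B,\qquad C_k=C[w(\cdot-k)].
\]

For a finite set $\Sigma\subset\Z$ let $V^\Sigma$ be obtained from $V$
by deleting all blocks between layers $l,l'$ such that $l\leq k<l'$
for some $k\in\Sigma$. Then $\|V^\Sigma\|\leq\|V\|$. We write
$K^\Sigma=K_0+V^\Sigma$ and $G^\Sigma(z)=(K^\Sigma-z)^{-1}$.

\begin{lem}
  \label{lem:cut}
  For all $\Sigma$ and $k$ one has
  $K^\Sigma-K^{\Sigma\cup\{k\}}=C_kYC_k$, where $Y$ is Hermitian and
  $\|Y\|\leq\|w\|^2$. Moreover, $V1_{\{k\}}(N)=C_kY'C_k$ with a
  bounded operator $Y'$.
\end{lem}

\begin{proof}
  The nonzero blocks of $Y$ join layers $l\leq k<l'$, and they are the
  blocks of $v$ divided by $w(l-k)w(l'-k)$. By monotonicity,
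  $w(l'-l)^4\leq w(l-k)^2w(l'-k)^2$. Hence their norms are at most
  $w(l-k)w(l'-k)$, which proves the bound on $Y$. The operator $Y'$
  has a single nonzero column, with blocks of norm at most
  $w(l-k)^3/w(0)$.
\end{proof}

We shall use three results of trace class theory.
\begin{itemize}
\item[(F1)] An analytic trace class valued function in the upper
  half-plane with non-negative imaginary part has non-tangential
  limits in the Hilbert--Schmidt norm almost everywhere on $\R$
  \cite{Naboko}.
\item[(F2)] If $A$ is self-adjoint and $A_1,A_2$ are Hilbert--Schmidt,
  then the limits $A_1(A-E\mp\ii0)^{-1}A_2$ exist in the
  Hilbert--Schmidt norm for a.e.\ $E$. The set on which their
  Hilbert--Schmidt norm exceeds $s$ has measure at most
  $c\|A_1\|_2\|A_2\|_2/s$, with an absolute constant
  \cite[Section~3]{AENSS}.
\item[(F3)] If $A,A'$ are self-adjoint, $D$ is bounded and
  $(A-\ii)^{-1}D-D(A'-\ii)^{-1}$ is trace class, then
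  $e^{\ii tA}De^{-\ii tA'}P_\ac(A')$ has strong limits as
  $t\to\pm\infty$, see \cite{Pearson} and \cite[Chapter~6]{Yafaev}.
\end{itemize}

The letter $\Gamma$ will denote any $1$-periodic function
$\Gamma(E)\geq1$ with $\int_0^1\log\Gamma\,\dd E\leq c$. The function
may depend on the weights, cuts and lengths involved, but the constant
$c$ may not. Sums, products and translates of such functions are of
the same kind.

\begin{lem}
  \label{lem:apriori}
  Let $K'=K_0+V'$, where $V'$ is Hermitian, commutes with $T_{(1,0)}$
  and satisfies $\|V'\|\leq\|V\|$. Then
  \begin{equation}
    \label{eq:HS}
    \|C[a](K'\pm\ii)^{-1}\|_2\leq c\|a\|.
  \end{equation}
  The following boundary values exist in the Hilbert--Schmidt norm for
  a.e.\ $E$, and
  \begin{equation}
    \label{eq:apriori}
    \|C[a](K'-E\mp\ii0)^{-1}C[b]\|_2\leq\|a\|\|b\|\,\Gamma(E).
  \end{equation}
\end{lem}

\begin{proof}
  By the spectral theorem for $H_0$,
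  \[
  \|C[a](K_0\pm\ii)^{-1}\|_2^2\leq\|a\|^2\|B\|_2^2\,
  \sup_{t\in\R}\sum_{n_1\in\Z}\frac{1}{(n_1+t)^2+1}\,,
  \]
  and the resolvent identity gives (\ref{eq:HS}). The left side of
  (\ref{eq:apriori}) is $1$-periodic, as one sees by conjugating with
  $T_{(1,0)}$. For $E\in[0,1]$ split the resolvent by the spectral
  projection of $K'$ on $[-1,2]$. By (\ref{eq:HS}), the outer part is
  continuous up to the real axis and bounded by $c\|a\|\|b\|$, and
  (F2) applies to the inner part.
\end{proof}

Let $P_\ac$ be the projection onto the absolutely continuous subspace
$\sK_\ac$ of $K$. By Lemma~\ref{lem:cut},
$[K,\chi_k]=C_k[Y,\chi_k]C_k$. Thus (\ref{eq:HS}) and (F3) give the
existence of
\[
P_k^\pm=\slim_{t\to\pm\infty}e^{\ii tK}\chi_ke^{-\ii tK}P_\ac .
\]
These operators commute with $K$, so their ranges lie in $\sK_\ac$. It
follows that they are orthogonal projections. They decrease as $k$
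increases.

\section{Absence of perfect transmission}

\begin{define}
  We say that $K$ has \emph{perfect transmission} if there is a
  nonzero vector $\varphi\in\sK_\ac$ such that either
  $P_0^+\varphi=\varphi$ and $P_0^-\varphi=0$, or
  $P_0^-\varphi=\varphi$ and $P_0^+\varphi=0$.
\end{define}

In this section and the next one we write $C=C_0$, $\chi_+=\chi_0$,
$\chi_-=1-\chi_0$, $A=K^{\{0\}}$ and $K=A+CYC$. The operator $A$
commutes with $\chi_\pm$. Set
\[
F_\pm(\alpha,z)=C\chi_\pm(A-z)^{-1}C,\qquad
X(\alpha,E)=F_+(\alpha,E+\ii0)+F_-(\alpha,E-\ii0).
\]

\begin{lem}
  \label{lem:det}
  The operator $1+X(\alpha,E)Y$ is invertible for almost every
  $(\alpha,E)\in\R^2$.
\end{lem}

\begin{proof}
  Subtracting $\alpha/2$ from $A$ only translates the variable $E$. So
  we may suppose that
  \[
  A=N_1+\alpha\widetilde N+H_0+V^{\{0\}},\qquad
  \widetilde N=N-\tfrac12 .
  \]
  Now allow $\Im\alpha=-y\leq0$, and let $A_\pm$ be the restrictions
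  of $A$ to $\Ran\chi_\pm$. Each is the sum of a normal operator with
  imaginary part $\mp y|\widetilde N|$ and a bounded Hermitian
  operator. Hence
  \begin{equation}
    \label{eq:diss}
    \|(A_\pm-z)^{-1}\|\leq(y/2\pm\Im z)^{-1}
    \quad\textrm{if}\quad y/2\pm\Im z>0.
  \end{equation}
  In particular, for real $E$ both $F_+(\alpha,E)$ and $F_-(\alpha,E)$
  are analytic in the same half-plane $\Im\alpha<0$.

  Fix $E$ and put $R(\alpha)=(A_+-E)^{-1}\chi_+$. Let $R_0(\alpha)$ be
  the same operator without $V^{\{0\}}$. For $\kappa\geq1/2$ and real
  $t$ we have
  \[
  \sum_{n_1\in\Z}\frac{\kappa}{(n_1+t)^2+y^2\kappa^2}
  \leq c\,(y^{-1}+y^{-2}).
  \]
  Consequently $R_0|\widetilde N|^{1/2}$ is bounded and
  $CR_0|\widetilde N|^{1/2}$ is Hilbert--Schmidt. By the resolvent
  identity, $CR|\widetilde N|^{1/2}$ and $|\widetilde N|^{1/2}RC$ are
  Hilbert--Schmidt, locally uniformly in $\alpha$. Therefore
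  $F_+(\alpha,E)$ is Hilbert--Schmidt, and the operators
  \begin{align*}
    F_+(\alpha,E)-F_+(\alpha',E)
    &=(\alpha'-\alpha)\,CR(\alpha)\widetilde NR(\alpha')C,\\
    \Im F_+(\alpha,E)&=y\,CR(\alpha)^\ast\widetilde NR(\alpha)C\geq0
  \end{align*}
  are trace class. Thus (F1) applies to
  $\alpha\mapsto F_+(-\alpha,E)-\Re F_+(-\ii,E)$. The same argument
  works for $-F_-$. We conclude that $F_\pm(\cdot,E)$ have
  non-tangential limits $F_\pm^\sharp(\alpha,E)$ in the
  Hilbert--Schmidt norm for a.e.\ real $\alpha$.

  The regularized determinant $\det_2(1+\cdot)$ is continuous and
  analytic on the Hilbert--Schmidt class, and it vanishes exactly when
  its argument is not invertible \cite[Chapter~9]{SimonTI}. The
  function
  \[
  \alpha\mapsto{\det}_2\big(1+(F_+(\alpha,E)+F_-(\alpha,E))Y\big)
  \]
  is analytic in the lower half-plane, and by (\ref{eq:diss}) it is
  nonzero for large $y$. By the Lusin--Privalov uniqueness theorem, a
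  nonzero analytic function cannot have non-tangential limit zero on a
  set of positive measure. Using Fubini's theorem we find that
  $1+(F_+^\sharp+F_-^\sharp)Y$ is invertible for a.e.\ $(\alpha,E)$.

  It remains to check that
  $F_\pm^\sharp(\alpha,E)=F_\pm(\alpha,E\pm\ii0)$ almost everywhere.
  For $f\in\sK$ the function
  \[
  b(\alpha,z)=\big(\langle f,F_+(\alpha,z)f\rangle+\ii\big)^{-1}
  \]
  is bounded and analytic for $\Im\alpha<0$, $\Im z>0$. It is
  continuous when either variable tends to the real axis and the other
  is kept fixed. Apply the Poisson formula first in $\alpha$ and then
  in $z$. This represents $b$ as the double Poisson integral of
  $(\langle f,F_+(\alpha,E+\ii0)f\rangle+\ii)^{-1}$. The opposite
  order gives the same representation with $F_+^\sharp(\alpha,E)$. The
  Poisson integral is injective on $L^\infty(\R^2)$, so the two
  boundary functions agree a.e. Let $f$ run over a countable dense
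  set. The argument for $F_-$ is the same, with $\Im z<0$ and $-\ii$
  in place of $\ii$.
\end{proof}

\begin{prop}
  \label{prop:noPT}
  For almost every $\alpha$, $K$ does not have perfect transmission.
\end{prop}

\begin{proof}
  Take $\alpha$ such that $1+X(\alpha,E)Y$ is invertible for a.e.\
  $E$. Suppose that $P_0^+\varphi=\varphi$ and $P_0^-\varphi=0$. For
  $z=E+\ii\eta$, $\eta>0$, put $\psi=G(z)\varphi-G(\bar z)\varphi$.
  Then
  \[
  (K-z)\psi=2\ii\eta\,G(\bar z)\varphi,\qquad
  (K-\bar z)\psi=2\ii\eta\,G(z)\varphi .
  \]
  Insert $K=A+CYC$. Apply $C\chi_+(A-z)^{-1}$ to the first equation
  and $C\chi_-(A-\bar z)^{-1}$ to the second, and add the results:
  \begin{multline}
    \label{eq:mixed}
    \big(1+(F_+(\alpha,z)+F_-(\alpha,\bar z))Y\big)C\psi\\
    =2\ii\eta\,C(A-z)^{-1}\chi_+G(\bar z)\varphi
    +2\ii\eta\,C(A-\bar z)^{-1}\chi_-G(z)\varphi .
  \end{multline}
  By the Plancherel formula, as $\eta\to0$,
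  \[
  \eta\int_\R\|\chi_+G(\bar z)\varphi\|^2\dd E
  =2\pi\eta\int_{-\infty}^0e^{2\eta t}\|\chi_+e^{-\ii tK}\varphi\|^2\dd t
  \longrightarrow\pi\|P_0^-\varphi\|^2=0 .
  \]
  Likewise $\eta\int\|\chi_-G(z)\varphi\|^2\dd E$ tends to
  $\pi\|\varphi-P_0^+\varphi\|^2=0$. On the other hand,
  \[
  \eta\|C(A-z)^{-1}\|^2=\eta\|C(A-\bar z)^{-1}\|^2
  =\|\Im C(A-z)^{-1}C\|
  \]
  stays bounded for a.e.\ $E$, by Lemma~\ref{lem:apriori}. So along a
  suitable sequence $\eta\to0$ the right side of (\ref{eq:mixed})
  tends to zero for a.e.\ $E$.

  By (\ref{eq:HS}) and (F2), $C\psi$ has a limit $h(E)$ for a.e.\ $E$.
  We obtain $(1+XY)h=0$, whence $h=0$ a.e. But
  $\langle f,h(E)\rangle/2\pi\ii$ is the density of the absolutely
  continuous spectral measure of the pair $Cf,\varphi$. It follows
  that $Ce^{-\ii tK}\varphi=0$ for all $t$. Since
  $[K,\chi_+]=C[Y,\chi_+]C$, the norm $\|\chi_+e^{-\ii tK}\varphi\|$
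  is constant, and so $\varphi=0$.

  If the roles of $P_0^+$ and $P_0^-$ are reversed, interchange $z$
  and $\bar z$. This leads to $(1+X^\ast Y)h=0$. The operator
  $1+X^\ast Y=(1+YX)^\ast$ is invertible together with $1+XY$, and
  again $\varphi=0$.
\end{proof}

\section{Completeness of the wave operators}

We identify $\sK_\ac$ with a subspace of $L^2(\R,\mathfrak f)$, where
$\mathfrak f$ is a separable Hilbert space, in such a way that $K$
becomes multiplication by $E$. Let $\sM$ be the dense set of those
$\varphi\in\sK_\ac$ which are bounded functions of $E$ with bounded
support. By (\ref{eq:HS}), $CP_\ac$ is locally an integral operator of
the Hilbert--Schmidt class. This means that there are operators
$Z(E):\mathfrak f\to\sK$, with $\|Z(E)\|_2$ locally square integrable,
such that
\[
Ce^{-\ii tK}\varphi=\int_\R e^{-\ii tE}Z(E)\varphi(E)\,\dd E,\qquad
\varphi\in\sM.
\]
Multiplication by $Z$ vanishes on the orthogonal complement of
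$\sK_\ac$ in $L^2(\R,\mathfrak f)$.

Set $J_k=P_k^+-P_k^-$ and $\widehat Y=2\pi\ii[Y,\chi_0]$. Let $\RR$ be
the Riesz projection which restricts the Fourier transform
$\int e^{-\ii tE}g(E)\dd E$ to $t>0$. Integrate the derivative of
$\langle e^{-\ii tK}\psi,\chi_0e^{-\ii tK}\varphi\rangle$ over $t>0$
and over $\R$. For $\psi,\varphi\in\sM$ this gives
\begin{equation}
  \label{eq:flux}
  \langle\psi,(P_0^+-\chi_0)\varphi\rangle
  =\langle Z\psi,\RR\widehat YZ\varphi\rangle,\qquad
  \langle\psi,J_0\varphi\rangle=\langle Z\psi,\widehat YZ\varphi\rangle .
\end{equation}
Thus $J_0$, extended by zero, is multiplication by the compact
Hermitian operators $J(E)=Z(E)^\ast\widehat YZ(E)$, and
$\|J(E)\|\leq1$ a.e.

\begin{lem}
  \label{lem:Hankel}
  Let $\psi_k,\varphi_k\in\sM$ be uniformly bounded functions
  supported in a common bounded interval $\Delta$, and let
  $\psi_k\to0$ weakly. Then
  \[
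  \langle\psi_k,(P_0^+-\chi_0)\varphi_k\rangle
  -\langle\psi_k,\RR J_0\varphi_k\rangle\longrightarrow0 .
  \]
\end{lem}

\begin{proof}
  Let $\Delta'=\{E\in\Delta;\ \|Z(E)\|_2\leq s\}$. Multiplying
  $\psi_k$ and $\varphi_k$ by $1_{\Delta'}$ changes the expression by
  at most $c|\Delta\setminus\Delta'|^{1/2}$, which is small for large
  $s$. We may therefore suppose that the vectors are supported in
  $\Delta'$, and replace $Z$ by $1_{\Delta'}Z$. Then
  $g_k=\widehat YZ\varphi_k$ is bounded in $L^2\cap L^\infty$, and by
  (\ref{eq:flux}) the expression equals
  $\langle[\RR,Z]\psi_k,g_k\rangle$.

  Let $Z'$ be a smooth, compactly supported function with
  Hilbert--Schmidt values. The kernel of $[\RR,Z']$ is a multiple of
  $(Z'(E)-Z'(E'))/(E-E')$. So this operator is Hilbert--Schmidt and
  $[\RR,Z']\psi_k\to0$ in norm. Furthermore,
  \begin{align*}
    |\langle[\RR,Z-Z']\psi_k,g_k\rangle|
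    &\leq\|(Z-Z')\psi_k\|\|g_k\|+\|\psi_k\|\|(Z-Z')^\ast g_k\|\\
    &\leq c\Big(\int_\R\|Z-Z'\|_2^2\,\dd E\Big)^{1/2},
  \end{align*}
  and the last quantity can be made arbitrarily small.
\end{proof}

\begin{prop}
  \label{prop:escape}
  If $K$ does not have perfect transmission then, in the strong sense,
  $P_k^\pm\to0$ as $k\to+\infty$ and $P_k^\pm\to P_\ac$ as
  $k\to-\infty$.
\end{prop}

\begin{proof}
  Let $\Omega^\pm$ be the limits of the decreasing projections
  $P_k^\pm$ as $k\to+\infty$, and let $J_\infty=\Omega^+-\Omega^-$.
  Put $S_k=T_{(-\lfloor k\alpha\rfloor,k)}$. By (\ref{eq:cov}), $S_k$
  preserves $\sK_\ac$ and translates spectral measures by less than
  $1$. Moreover $S_k^\ast\chi_0S_k=\chi_k$,
  $S_k^\ast P_0^\pm S_k=P_k^\pm$, and $S_k\to0$ weakly. Hence for
  $\psi,\varphi\in\sM$ Lemma~\ref{lem:Hankel} applies to $S_k\psi$ and
  $S_k\varphi$. It gives
  \[
  \langle\psi,(P_k^+-\chi_k)\varphi\rangle
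  -\langle\psi,\rho_kJ_k\varphi\rangle\longrightarrow0,
  \]
  where the operator $0\leq\rho_k\leq1$ in $\sK_\ac$ is defined by
  $\langle\psi,\rho_k\varphi\rangle=\langle S_k\psi,\RR S_k\varphi\rangle$.
  Let $\rho$ be a weak limit point of $\rho_k$. Since $\chi_k\to0$ and
  $J_k\to J_\infty$ strongly, we obtain
  \begin{equation}
    \label{eq:rho}
    \Omega^+=\rho\,(\Omega^+-\Omega^-).
  \end{equation}
  Taking adjoints, also $\Omega^+=J_\infty\rho$. So $\Omega^+$
  commutes with $J_\infty$, and hence with $\Omega^-$. Then
  $J_\infty\Omega^+\Omega^-=0$, and (\ref{eq:rho}) yields
  $\Omega^+\Omega^-=\rho J_\infty\Omega^+\Omega^-=0$. Thus
  $J_\infty=\pm1$ on $\Ran\Omega^\pm$.

  Suppose that one of $\Omega^\pm$ is nonzero. As it commutes with
  $K$, its range contains a unit vector $\varphi\in\sM$, and
  \[
  \int_\R\|J(E)\|\,\|(S_k\varphi)(E)\|^2\,\dd E
  \geq|\langle\varphi,J_k\varphi\rangle|\longrightarrow1 .
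  \]
  The probability densities $\|(S_k\varphi)(E)\|^2$ are uniformly
  bounded and have a common bounded support. Therefore $\|J(E)\|=1$ on
  a set of positive measure. By compactness, $J(E)$ has the eigenvalue
  $1$ or $-1$ on this set, and so one of these numbers is an
  eigenvalue of $J_0=P_0^+-P_0^-$. This means that $K$ has perfect
  transmission, a contradiction.

  For $k\to-\infty$ let $\Omega^\pm=P_\ac-\lim P_k^\pm$. Now
  $P_k^+-\chi_k\to-\Omega^+$ and $J_k\to\Omega^--\Omega^+$ on
  $\sK_\ac$. We arrive at (\ref{eq:rho}) again and conclude in the
  same way.
\end{proof}

\begin{thm}
  \label{thm:KR}
  Let $H_0$ be any self-adjoint operator and let $V$ satisfy
  (\ref{eq:smooth}). For every $\omega_1\neq0$ and almost every
  $\omega_2$, the wave operators
  \[
  \slim_{t\to\pm\infty}e^{\ii tK}e^{-\ii tK_0}P_\ac(K_0)
  \]
  exist and their ranges equal $\sK_\ac$. In particular, the
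  absolutely continuous parts of $K$ and $K_0$ are unitarily
  equivalent. If $H_0$ has no absolutely continuous spectrum then
  neither has $K$.
\end{thm}

\begin{proof}
  The projection $D_k=\chi_{-k}-\chi_k$ commutes with $K_0$. By
  Lemma~\ref{lem:cut} and (\ref{eq:HS}), the operators
  $(K\pm\ii)^{-1}VD_k(K_0\pm\ii)^{-1}$ are trace class. By (F3), both
  \[
  e^{\ii tK}D_ke^{-\ii tK_0}P_\ac(K_0)\quad\textrm{and}\quad
  e^{\ii tK_0}D_ke^{-\ii tK}P_\ac
  \]
  converge strongly as $t\to\pm\infty$. Letting $k\to\infty$ in the
  first expression proves the existence of the wave operators. For
  $\varphi\in\sK_\ac$,
  \[
  \lim_{t\to\pm\infty}\|(1-D_k)e^{-\ii tK}\varphi\|^2
  =\|P_k^\pm\varphi\|^2+\|\varphi-P_{-k}^\pm\varphi\|^2 .
  \]
  For a.e.\ $\alpha$ this tends to zero as $k\to\infty$, by
  Propositions~\ref{prop:noPT} and~\ref{prop:escape}. Hence
  $e^{\ii tK_0}e^{-\ii tK}\varphi$ converges, and this is equivalent
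  to completeness.
\end{proof}

\section{Barriers in the frequency lattice}

In this section and the next one we assume that $H_0$ has an
orthonormal basis of eigenvectors $f_j$, $j\geq1$, with eigenvalues
$h_j$, and that for some $a\geq1$
\begin{equation}
  \label{eq:rapid}
  |h_j|\leq cj^a,\qquad
  \langle f_i,V_mf_j\rangle=O\big((|m|+i+j)^{-\infty}\big).
\end{equation}
As usual, $O(L^{-\infty})$ means $O(L^{-p})$ for every $p$. Condition
(\ref{eq:smooth}) follows from (\ref{eq:rapid}). In (\ref{eq:fact}) we
now take $Bf_j=j^{-1}f_j$ and a rapidly decreasing weight $w$. Let
$\Pi_M$ be the projection onto the span of $f_1,\ldots,f_M$. Then
\[
\varepsilon(L):=\Big(\sum_{|k|\geq L}w(k)^2\Big)^{1/2}=O(L^{-\infty}),
\qquad\|v-\Pi_Mv\Pi_M\|=O(M^{-\infty}).
\]

We call $\alpha$ \emph{regular} if $K$ has no absolutely continuous
spectrum and $\inf_{q\geq1}q^2\dist(q\alpha,\Z)>0$. By
Theorem~\ref{thm:KR}, almost every $\alpha$ is regular. In this
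section $\alpha$ is a fixed regular number, on which the constants may
depend. Set
\[
\tau_L(E)=\|C_0G(E+\ii0)C_L\|_2 .
\]
By Lemma~\ref{lem:apriori}, $\tau_L\leq\Gamma$. By (\ref{eq:cov}),
$\|C_kG(E+\ii0)C_{k+L}\|_2=\tau_L(E-k\alpha)$.

\begin{lem}
  \label{lem:initial}
  For every $\delta>0$ there are arbitrarily large $L$ such that
  \[
  |\{E\in[0,1];\ \tau_L(E)>\delta\}|\leq\delta .
  \]
\end{lem}

\begin{proof}
  The measure $\nu(S)=\|C_01_S(K)\|_2^2$ is locally finite,
  $1$-periodic and singular, and $\|1_S(K)C_L\|_2^2=\nu(S-L\alpha)$.
  By (\ref{eq:HS}) we can fix $r$ so that the spectrum outside
  $[-r,r]$ contributes at most $\delta/3$ to $\tau_L(E)$, for all $L$
  and $E\in[0,1]$.

  Given $\epsilon>0$, split $[-r,r]$ into a finite union of intervals
  $O$ with $|O|<\epsilon$ and its complement $O'$ with
  $\nu(O')<\epsilon$. By Weyl's equidistribution theorem, the Ces\`aro
  means of $\nu(O-L\alpha)$ converge to $|O|\,\nu([0,1))$. Hence
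  $\nu(O-L\alpha)\leq c\epsilon$ for infinitely many $L$. For these
  $L$, and for both $S=O$ and $S=O'$,
  \[
  \|C_01_S(K)\|_2\,\|1_S(K)C_L\|_2\leq c\sqrt{r\epsilon}\,.
  \]
  By (F2), the contributions of $O$ and $O'$ are at most $\delta/3$
  outside a set of measure $c\sqrt{r\epsilon}/\delta$. It suffices to
  take $\epsilon$ small.
\end{proof}

\begin{lem}
  \label{lem:glue}
  If $L'\geq3L$ then, for a.e.\ $E$,
  \[
  \tau_{L'}(E)\leq\Gamma(E)
  \big(\tau_L(E)\,\tau_L(E-L\alpha)+\varepsilon(L)\big).
  \]
\end{lem}

\begin{proof}
  Let $k,l\geq L$ and $G'=G^{\{k\}}$. By Lemma~\ref{lem:cut} and the
  resolvent identity,
  \begin{align*}
    C_0GC_{k+l}&=C_0G'C_{k+l}-(C_0G'C_k)\,Y\,(C_kGC_{k+l}),\\
    C_0G'C_k&=(C_0GC_k)(1+YC_kG'C_k).
  \end{align*}
  Since $G'$ commutes with $\chi_k$,
  \[
  C_0G'C_{k+l}=C_0\chi_kG'C_{k+l}+C_0G'(1-\chi_k)C_{k+l}.
  \]
  At $E+\ii0$ both terms are bounded by $\Gamma\varepsilon(L)$,
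  according to (\ref{eq:apriori}). Altogether,
  \[
  \tau_{k+l}(E)\leq\Gamma(E)
  \big(\tau_k(E)\,\tau_l(E-k\alpha)+\varepsilon(L)\big).
  \]
  Use this first with $k=2L$, $l=L'-2L$ and the bound
  $\tau_l\leq\Gamma$, and then with $k=l=L$.
\end{proof}

\begin{lem}
  \label{lem:decay}
  There are $\beta>0$ and $\gamma_0(M)=O(M^{-\infty})$ such that, for
  all large $M$,
  \[
  |\{E\in[0,1];\ \tau_M(E)\leq\gamma_0(M)\}|\geq\beta .
  \]
\end{lem}

\begin{proof}
  Let $0<\delta<1/2$ and $\delta_k=\delta^{2^k}$. Choose $L_0$ as in
  Lemma~\ref{lem:initial}, with $\varepsilon(L_0)\leq\delta^2$. Let
  $L_{k+1}$ be the least integer satisfying $L_{k+1}\geq3L_k$ and
  $\varepsilon(L_{k+1})\leq\delta_{k+1}^2$. The rapid decay of
  $\varepsilon$ implies $\log L_k=o(2^k)$. By Lemma~\ref{lem:glue},
  \[
  \tau_{L_{k+1}}(E)+\delta_{k+1}\leq2\Gamma(E)
  \big(\tau_{L_k}(E)+\delta_k\big)
  \big(\tau_{L_k}(E-L_k\alpha)+\delta_k\big).
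  \]
  So the numbers $s_k=\int_0^1\log(\tau_{L_k}+\delta_k)\dd E$ satisfy
  $s_{k+1}\leq2s_k+c_0$, where $c_0>0$ is independent of $\delta$ and
  $k$. Moreover $s_0\leq(1-\delta)\log(2\delta)+c$. Fix $\delta$ so
  small that $s_0\leq-c_0-1$. Then $s_k\leq-2^k$ for all $k$.

  The integrand in $s_k$ is at least $-2^k|\log\delta|$. Consequently
  $\tau_{L_k}+\delta_k\leq\exp(-2^{k-1})$ on a subset of $[0,1]$ of
  measure at least $2\beta:=1/(2|\log\delta|)$. Given $M$, take the
  largest $k$ with $3L_k\leq M$. Then $\log M=o(2^k)$, and
  Lemma~\ref{lem:glue} gives $\tau_M\leq\Gamma(\tau_{L_k}+\delta_k)$.
  By Chebyshev's inequality, $\Gamma\leq c$ outside a subset of
  $[0,1]$ of measure $\beta$. So we can set
  $\gamma_0(M)=c\exp(-2^{k-1})$.
\end{proof}

For a finite set $I\subset\Z$ let $P_{I,M}=1_I(N)\Pi_M$. Let $K_{I,M}$
be the compression of $K$ to $\Ran P_{I,M}$, and let $G_{I,M}(E)$ be
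its resolvent, extended by zero. The operator $K_{I,M}$ is the sum of
$-\ii\partial_{\theta_1}$ and a periodic Hermitian matrix function of
size at most $M\cdot\#I$. By the Floquet theorem its spectrum is
discrete and $1$-periodic, with at most $M\cdot\#I$ eigenvalues per
period, counting multiplicities.

\begin{prop}
  \label{prop:barrier}
  There are $c_1>0$ and $\gamma(M)=O(M^{-\infty})$ with the following
  property. For all large $M$ and every $E\in\R$, each interval of
  length $c_1M^4$ contains an integer $k$ such that, for
  $I=(k,k+M]\cap\Z$,
  \begin{equation}
    \label{eq:barrier}
    E\notin\Spec K_{I,M},\qquad
    \|(1-\chi_k)\big(V-VG_{I,M}(E)V\big)\chi_{k+M}\|\leq\gamma(M).
  \end{equation}
\end{prop}

We call such a set $I$ a \emph{barrier} at the energy $E$.

\begin{proof}
  First let $k=0$ and $\Sigma=\{0,M\}$. By Lemma~\ref{lem:cut}, with
  uniformly bounded $Y_1$ and $Y_2$,
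  \[
  C_0G^\Sigma C_M=(1+C_0G^{\{0\}}C_0Y_1)(C_0GC_M)(1+Y_2C_MG^\Sigma C_M).
  \]
  Next,
  \[
  C_01_I(N)G^\Sigma C_M=C_0G^\Sigma C_M-C_0\chi_MG^\Sigma C_M
  -C_0G^\Sigma(1-\chi_0)C_M .
  \]
  Finally, let $G'$ be the resolvent of $K_0+\Pi_MV^\Sigma\Pi_M$. Then
  $G_{I,M}=P_{I,M}G'$ and
  \[
  1_I(N)(G'-G^\Sigma)=G^\Sigma\,C[1_I]\,(v-\Pi_Mv\Pi_M)\,C[1_I]\,G' .
  \]
  Applying (\ref{eq:apriori}) to these three identities we get
  \[
  \|C_0G_{I,M}(E)C_M\|_2\leq\Gamma(E)\big(\tau_M(E)+O(M^{-\infty})\big)
  \quad\textrm{for a.e.\ }E.
  \]
  By Lemma~\ref{lem:decay}, the left side is at most some positive
  $\gamma_1(M)=O(M^{-\infty})$ on a subset of $[0,1]$ of measure at
  least $\beta/2$.

  The square of the left side is the restriction to $\R$ of
  \[
  \phi(E)=\Tr\big(C_0G_{I,M}(E)C_M^2G_{I,M}(E)C_0\big).
  \]
  This function is meromorphic and $1$-periodic. It has at most $M^2$
  poles per period, each of order at most two, and it tends to zero as
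  $|\Im E|\to\infty$. Hence it is a rational function of
  $e^{2\pi\ii E}$ of degree at most $2M^2$. The eigenvalues of
  $K_{I,M}$ and the solutions of $\phi=\gamma_1(M)^2$ therefore divide
  $(0,1)$ into at most $3M^2+1$ open intervals. On one of them, of
  length at least $cM^{-2}$, we have $\phi\leq\gamma_1(M)^2$.

  By Lemma~\ref{lem:cut}, the norm in (\ref{eq:barrier}) with $k=0$ is
  at most
  \[
  \|(1-\chi_0)V\chi_M\|+\|w\|^4\,\|C_0G_{I,M}(E)C_M\|,
  \]
  and the first term is $O(M^{-\infty})$. So (\ref{eq:barrier}) holds
  with $k=0$ for all $E$ in an arc of $\R/\Z$ of length $cM^{-2}$. By
  (\ref{eq:cov}), it holds for $k$ and $E$ whenever $E-k\alpha$ lies
  in this arc.

  By Dirichlet's theorem, for each $n\geq1$ there is a reduced
  fraction $p/q$ with $q\leq n$ and $|q\alpha-p|\leq1/n$. Since
  $\alpha$ is regular, $q^2\geq cn$. Hence any $n$ consecutive
  multiples of $\alpha$ meet every arc of length $c'n^{-1/2}$. Take
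  $n$ to be a large multiple of $M^4$.
\end{proof}

\section{Bounds on transition amplitudes}

Let $\mu_f$ denote the spectral measure of $K$ associated with
$f\in\sK$. Throughout this section the scales $L$ and $M$ are related
by $M=\lfloor L^{1/8}\rfloor$, and intervals of layers are intervals
in $\Z$.

\begin{lem}
  \label{lem:conc}
  Let $\alpha$ be regular. Let $f\in\Ran P_{\{k\},M}$ be a unit vector
  and let $\Lambda\supset[k-L,k+L]$ be a finite interval. Then,
  uniformly in $k$, $f$ and $\Lambda$,
  \[
  \mu_f\big(\{E;\ |E|\leq L,\
  \dist(E,\Spec K_{\Lambda,M})\geq L^{-4}\}\big)=O(L^{-\infty}).
  \]
\end{lem}

\begin{proof}
  Take $E$ in the indicated set, so that
  $\|G_{\Lambda,M}(E)\|\leq L^4$. Let $I=(l,l+M]\subset\Lambda$ be a
  barrier at $E$. The compression of $G_{\Lambda,M}(E)$ to the layers
  $\Lambda\setminus I$ is the inverse of the Schur complement
  \[
  D=K_{\Lambda\setminus I,M}-E
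  -P_{\Lambda\setminus I,M}VG_{I,M}(E)VP_{\Lambda\setminus I,M}.
  \]
  By (\ref{eq:barrier}), $\|[D,\chi_l]\|\leq\gamma(M)$. The identity
  $[D^{-1},\chi_l]=-D^{-1}[D,\chi_l]D^{-1}$ gives
  \[
  \|\chi_{l+M}G_{\Lambda,M}(E)(1-\chi_l)\|\leq L^8\gamma(M).
  \]
  Since $M^4\leq L^{1/2}$, Proposition~\ref{prop:barrier} provides a
  barrier on each side of $k$, within distance $L/2$. Hence the
  component of $g=G_{\Lambda,M}(E)f$ in the layers $|N-k|>L/2$ has
  norm $O(L^{-\infty})$. Together with $\|g\|\leq L^4$ and
  (\ref{eq:rapid}) this shows that
  \[
  \|(K-E)g-f\|=\|(1-P_{\Lambda,M})Vg\|\leq\delta,
  \]
  where $0<\delta=O(L^{-\infty})$ depends only on $L$. Consequently
  \[
  \mu_f([E-\delta,E+\delta])\leq\delta^2(L^4+1)^2 .
  \]
  The set in question is covered by at most $2L/\delta+1$ such
  intervals, and the lemma follows.
\end{proof}

\begin{lem}
  \label{lem:double}
  Let $\Lambda_0=[-L,L]$ and $\Lambda_\pm=\pm[2L,7L]$. For almost
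  every $\alpha$,
  \begin{equation}
    \label{eq:double}
    \dist(\Spec K_{\Lambda_0,M},\Spec K_{\Lambda_\pm,M})\geq2L^{-4}
  \end{equation}
  for all sufficiently large $L$ of the form $2^s$, $s\in\N$.
\end{lem}

\begin{proof}
  Let $\alpha$ run over an interval of length one. The operator
  $K_{\Lambda,M}$ has a compact resolvent and depends on $\alpha$
  through the bounded term $\alpha N$. Its eigenvalues and
  eigenvectors can be chosen real analytic in $\alpha$
  \cite[Section~VII.3]{Kato}. The derivative of an eigenvalue is a
  mean value of $N$, so it lies between $\min\Lambda$ and
  $\max\Lambda$.

  If (\ref{eq:double}) fails then, by periodicity, it fails for two
  eigenvalues in $[-1,2]$. For each of the three operators at most
  $cL^2M$ branches visit $[-1,2]$, because the slopes are at most $7L$
  in absolute value. The difference between a branch for $\Lambda_0$
  and a branch for $\Lambda_\pm$ is monotone, with slope at least $L$
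  in absolute value. So (\ref{eq:double}) fails on a set of measure at
  most $c(L^2M)^2L^{-5}\leq cL^{-3/4}$. The Borel--Cantelli lemma
  completes the proof.
\end{proof}

A dense point spectrum may be destroyed even by a static perturbation
of rank one, for exceptional values of the coupling constant
\cite{DJLS}. For this reason we include a static coupling constant
among the parameters. For $x=(n,j)\in\Z^2\times\N$ put
\[
e_x=\delta_n\otimes f_j,\qquad|x|=|n_1|+|n_2|+j,\qquad
E_x=n_1+\alpha n_2+h_j .
\]

\begin{thm}
  \label{thm:stab}
  Assume (\ref{eq:rapid}). Let $Q\geq0$ be an operator in $\sH$ with
  $\langle f_i,Qf_j\rangle=O((i+j)^{-\infty})$, and let $u\in\Ran Q$.
  For every $\omega_1\neq0$ and almost every
  $(\omega_2,\lambda)\in\R^2$,
  \begin{equation}
    \label{eq:main}
    \sup_{t\in\R}\,
    |\langle e_x,e^{-\ii t(K+\lambda Q)}(\delta_0\otimes u)\rangle|
    =O(|x|^{-\infty}).
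  \end{equation}
  In particular, the propagator of $H_0+\lambda Q+V(\theta+\omega t)$
  satisfies
  \[
  \sup_{\theta\in\T^2}\,\sup_{t\in\R}\,
  |\langle f_j,U_\theta(t)u\rangle|=O(j^{-\infty}).
  \]
\end{thm}

\begin{proof}
  We absorb $\lambda Q$ into $V$, which preserves (\ref{eq:rapid}).
  Write $\varphi=\delta_0\otimes u$ and $\mu=\mu_\varphi$. The vector
  $\varphi$ lies in the range of the non-negative operator
  $1\otimes Q$. By the spectral averaging estimate
  \cite[Section~4]{CH}, $\int\mu(S)\,\dd\lambda\leq c|S|$ for all
  Borel sets $S$, the integral being taken over any fixed bounded
  interval. Hence for every $\alpha$ and a.e.\ $\lambda$,
  \begin{equation}
    \label{eq:aver}
    \sum_x|x|^{-4}\int_{|E-E_x|\leq1}|E-E_x|^{-1/2}\,\dd\mu(E)<\infty .
  \end{equation}
  Both (\ref{eq:main}) and (\ref{eq:aver}) define Borel sets of pairs
  $(\alpha,\lambda)$. By Fubini's theorem it is thus enough to prove
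  (\ref{eq:main}) when (\ref{eq:aver}) holds, $\alpha$ is regular and
  the conclusion of Lemma~\ref{lem:double} is valid.

  Let $\sigma$ be multiplication by $|n_1|+|n_2|+j^a$. By
  (\ref{eq:rapid}), $\|\sigma^pKf\|\leq c_p\|\sigma^{p+1}f\|$ for all
  $p\geq0$, and therefore
  \begin{equation}
    \label{eq:moments}
    \|K^pf\|\leq c_p\|\sigma^pf\|,\qquad p\in\N .
  \end{equation}
  In particular $\mu(\R\setminus[-L,L])=O(L^{-\infty})$. For any Borel
  set $S$ and all $t$,
  \[
  |\langle e_x,e^{-\ii tK}\varphi\rangle|
  \leq\|\varphi\|\,\mu_{e_x}(S)^{1/2}+\mu(\R\setminus S)^{1/2}.
  \]
  Let $R=|x|$ be large and let $\kappa=1/(20a)$. We distinguish three
  cases, and in each we find a set $S$ for which both terms are
  $O(R^{-\infty})$.

  (i) Suppose that $j>R^\kappa$. Then
  $\delta:=\|Ve_x\|^{1/2}+e^{-R}=O(R^{-\infty})$. Take
  $S=\{E;\ |E-E_x|>\delta\}$. Since $(K-E_x)e_x=Ve_x$, we have
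  $\mu_{e_x}(S)\leq\delta^2$. By (\ref{eq:aver}),
  $\mu(\R\setminus S)\leq cR^4\delta^{1/2}$.

  (ii) Suppose that $j\leq R^\kappa$ and $|n_2|>R^{1/2}$. Choose
  $L=2^s$ with $3L\leq|n_2|<6L$. Then $L>R^{1/2}/6$ and $j\leq M$.
  Take
  \[
  S=\{E;\ |E|\leq L,\ \dist(E,\Spec K_{\Lambda_0,M})<L^{-4}\}.
  \]
  We have $\|\varphi-\Pi_M\varphi\|=O(L^{-\infty})$. So
  Lemma~\ref{lem:conc} with $\Lambda=\Lambda_0$ gives
  $\mu(\R\setminus S)=O(L^{-\infty})$. One of the intervals
  $\Lambda_\pm$ contains $[n_2-L,n_2+L]$. The same lemma for this
  interval, combined with (\ref{eq:double}), gives
  $\mu_{e_x}(S)=O(L^{-\infty})$.

  (iii) Suppose that $j\leq R^\kappa$ and $|n_2|\leq R^{1/2}$. Then
  $|n_1|\geq R/2$. By (\ref{eq:cov}) and (\ref{eq:moments}),
  \[
  \|(K-n_1)^pe_x\|=\|K^pe_{(0,n_2,j)}\|\leq c_pR^{p/2}.
  \]
  For $S=[-R/4,R/4]$ this yields $\mu_{e_x}(S)\leq c_pR^{-p}$ for
  every $p$, and $\mu(\R\setminus S)=O(R^{-\infty})$ as noted above.

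  This proves (\ref{eq:main}). By (\ref{eq:prop}), the numbers
  $\langle e_{(n,j)},e^{-\ii tK}\varphi\rangle$ are the Fourier
  coefficients of the continuous function
  $\theta\mapsto\langle f_j,U_{\theta-\omega t}(t)u\rangle$. Summation
  over $n$ gives the last assertion.
\end{proof}

\begin{rem*}
  By (\ref{eq:main}) the trajectory of $\delta_0\otimes u$ is
  precompact, so this vector lies in the pure point subspace of
  $K+\lambda Q$. That subspace is invariant under the shifts. If $Q$
  is injective, it follows that $K+\lambda Q$ has a pure point
  spectrum for almost every $(\omega_2,\lambda)$.
\end{rem*}

\section{A solvable example: an exceptional frequency}

In Theorems~\ref{thm:KR} and~\ref{thm:stab} the words ``almost every
$\omega_2$'' cannot be replaced by an arithmetic condition. This is
seen from a known type of construction \cite{BJL}, which we recall.

Fix any $\alpha\in\R$ and let $\sH=\C^2$, $H_0=0$. The group $SU(2)$
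is simply connected, so there is a smooth map
$g:[0,2\pi]\times\T\to SU(2)$ such that $g(s,\vartheta)=1$ for $s$
near $0$ and
$g(s,\vartheta)=\operatorname{diag}(e^{\ii\vartheta},e^{-\ii\vartheta})$
for $s$ near $2\pi$. The formula
\[
V(s,\vartheta+\alpha s)=\ii\,\partial_sg(s,\vartheta)\,g(s,\vartheta)^{-1}
\]
defines a smooth Hermitian function on $\T^2$, and
$U_{(0,\vartheta)}(s)=g(s,\vartheta)$ for $\omega=(1,\alpha)$. After
the unitary substitution
$f(s,\vartheta+\alpha s)=g(s,\vartheta)\tilde f(s,\vartheta)$, relation
(\ref{eq:prop}) becomes
\[
(e^{-2\pi\ii K}\tilde f)(s,\vartheta+2\pi\alpha)
=\operatorname{diag}(e^{\ii\vartheta},e^{-\ii\vartheta})\,
\tilde f(s,\vartheta).
\]
In the Fourier basis with respect to $\vartheta$ this is, up to
phases, a direct sum of bilateral shifts. So the spectrum of $K$ is
purely absolutely continuous, while that of $K_0$ is pure point. At
this frequency the conclusion of Theorem~\ref{thm:KR} fails. So does
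that of Theorem~\ref{thm:stab} with $Q=1$ and $u\neq0$, for every
$\lambda$.

\section{An application to the Anderson model}

Let $\sH=\ell^2(\Z^d)$ and $H_0=\Delta+\xi$. Here $\Delta$ is the
discrete Laplacian, and the values $\xi_y$, $y\in\Z^d$, are
independent random variables with a common absolutely continuous law
of compact support.

We say that the model is \emph{localized} if, almost surely, $H_0$ has
semi-uniformly localized eigenfunctions in the sense of \cite{DJLS}.
This means that there are an orthonormal basis of eigenvectors $f_j$,
centers $y_j\in\Z^d$ and a number $b>0$ such that, for every
$\epsilon>0$,
\begin{equation}
  \label{eq:SULE}
  |f_j(y)|\leq c_\epsilon\,e^{\epsilon|y_j|-b|y-y_j|}.
\end{equation}
For a bounded density, this holds at any disorder if $d=1$ and at
large disorder for every $d$, see \cite{KS,Aizenman} and
\cite[Section~7]{DJLS}. It is also shown in \cite[Section~7]{DJLS}
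that under (\ref{eq:SULE}) the number of centers in the cube
$[-L,L]^d$ is asymptotic to $(2L+1)^d$.

Let $V(\theta)$ be multiplication by a real function $W(\theta,y)$
which is smooth in $\theta$ and satisfies
\begin{equation}
  \label{eq:W}
  \sup_{\theta,y}\,(1+|y|)^p\,|\partial_\theta^{\,l}W(\theta,y)|<\infty
\end{equation}
for all $p$ and all multi-indices $l$. This class contains the
exponentially decaying two-frequency drives of \cite{BW}, with no
restriction on their size.

\begin{thm}
  \label{thm:Anderson}
  Suppose that the model is localized and that $W$ satisfies
  (\ref{eq:W}). For every $\omega_1\neq0$ and almost every $\omega_2$,
  the following statements hold with probability one.
  \begin{itemize}
  \item[(i)] The quasi-energy operator $K$ has a pure point spectrum.
    It has an orthonormal basis of eigenfunctions which are smooth in
    $\theta$ and decay faster than any power of $|y|$.
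  \item[(ii)] For every finitely supported $\psi$ and every $p\geq0$,
    \[
    \sup_{\theta\in\T^2}\,\sup_{t\in\R}\,
    \sum_{y\in\Z^d}|y|^p\,|(U_\theta(t)\psi)(y)|^2<\infty .
    \]
  \item[(iii)] For every $\theta\in\T^2$ and every $\psi\in\sH$, the
    trajectory $U_\theta(t)\psi$ is almost periodic in $\sH$.
  \end{itemize}
\end{thm}

\begin{proof}
  Fix a potential $\xi$ for which (\ref{eq:SULE}) holds, and order the
  basis so that $|y_j|$ is non-decreasing. Then $1+|y_j|$ is
  comparable to $j^{1/d}$. Take $\epsilon=b/2$ in (\ref{eq:SULE}). We
  get $|f_j(y)|\leq ce^{-b|y_j|/4}$ for $|y|\leq|y_j|/4$, and
  $|f_j(y)|\leq ce^{-b|y|/4}$ for $|y|\geq2|y_j|$. The first bound and
  (\ref{eq:W}) imply $\|V_mf_j\|=O((|m|+j)^{-\infty})$. Since
  \[
  |\langle f_i,V_mf_j\rangle|\leq\min\{\|V_mf_j\|,\|V_{-m}f_i\|\}
  \]
  and $H_0$ is bounded, (\ref{eq:rapid}) is satisfied. The second
  bound implies $\||y|^pf_j\|\leq c_pj^{p/d}$.

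  Fix a site $y'$ and apply Theorem~\ref{thm:stab} with
  $u=\delta_{y'}$ and with $Q$ the projection onto $u$. We find that
  for a.e.\ $(\omega_2,\lambda)$ the quasi-energy operator with the
  potential $\xi+\lambda\delta_{y'}$ satisfies
  \begin{equation}
    \label{eq:dynloc}
    \sup_{t\in\R}\,
    \|(1+|n|+|y|)^pe^{-\ii tK}(\delta_0\otimes\delta_{y'})\|<\infty
    \quad\textrm{for all }p.
  \end{equation}
  This is a Borel condition on $\omega_2$ and the potential. By
  Fubini's theorem it holds for a.e.\ $\omega_2$, almost all
  $(\xi_y)_{y\neq y'}$ and Lebesgue almost every value of the
  potential at $y'$. The law of $\xi_{y'}$ is absolutely continuous.
  Hence, for a.e.\ $\omega_2$, (\ref{eq:dynloc}) holds almost surely
  for the original potential $\xi$, and simultaneously for all $y'$.

  By (\ref{eq:dynloc}) and (\ref{eq:cov}), each vector
  $\delta_n\otimes\delta_{y'}$ has a precompact trajectory. So $K$ has
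  a pure point spectrum. The projection of such a vector onto an
  eigenspace is a limit of time averages of
  $e^{\ii t(E-K)}(\delta_n\otimes\delta_{y'})$, and hence it decreases
  rapidly in $(n,y)$. The Gram--Schmidt procedure in each eigenspace
  gives (i).

  By (\ref{eq:prop}), $U_\theta(t)\delta_{y'}$ is the value of
  $\Phi(t)=e^{-\ii tK}(\delta_0\otimes\delta_{y'})$ at the point
  $\theta+\omega t$. Summing the Fourier series and using
  (\ref{eq:dynloc}) we obtain (ii).

  By (i), $\Phi(t)$ is almost periodic in $\sK$. By interpolation with
  (\ref{eq:dynloc}) it is almost periodic in each weighted norm, and
  so in $C(\T^2,\sH)$. Therefore $\Phi(t)(\theta+\omega t)$ is almost
  periodic for every $\theta$. This proves (iii) for
  $\psi=\delta_{y'}$. The general case follows by linearity, density
  and the unitarity of $U_\theta(t)$.
\end{proof}

\end{document}
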